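\documentclass{amsart}
\usepackage{amssymb,mathrsfs,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{hypU}{Hypothesis (U)}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cD}{\overline{\mathbb{D}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\second}{\operatorname{II}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

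\begin{document}

\title[The Plateau problem for extremal surfaces]{The Plateau problem for extremal surfaces of codimension two in 4D spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Plateau problem for spacelike surfaces with vanishing mean curvature vector in four-dimensional globally hyperbolic spacetimes obeying the null energy condition, in regions that can be shrunk to a point through untrapped spheres. Every smooth Jordan curve on such a sphere bounds a smooth, embedded, acausal extremal disc, and these discs form a compact set. No symmetry or smallness is assumed. The solutions are saddle points of the area, and we obtain them from an integral bound on the tilt function and a degree argument. The theorem applies, at finite cutoff, to the extremal surfaces of holography. Regions containing a black hole are not covered.
\end{abstract}

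\subjclass[2020]{53C42, 53C50, 58E12, 35J57}
\keywords{Plateau problem, extremal surface, null energy condition, tilt function, light segment}

\maketitle
\tableofcontents

\section{Introduction}

Given a closed spacelike curve $\Gamma$ in a spacetime $(M,g)$ of dimension $3+1$, we look for a spacelike surface $X^2\subseteq M^{3+1}$ such that
\begin{equation}\label{P}\tag{P}
\begin{cases}
\vec H_X=0,\\
\partial X=\Gamma,
\end{cases}
\end{equation}
where $\vec H_X$ is the mean curvature vector. Such surfaces are called \emph{extremal}. They are the Lorentzian counterpart of minimal surfaces in $3$-manifolds, and since the work of Hubeny, Rangamani \& Takayanagi \cite{HRT} their area has been used to compute entanglement entropy in time dependent spacetimes. The solutions of physical interest are \emph{acausal}: no two of their points are joined by a causal curve.

The Plateau problem has a rich theory when the normal bundle carries a definite metric. In the Riemannian case it was solved by Douglas, Rad\'o and Morrey, see \cite{DHS}. Embedded discs spanning curves on convex or mean convex surfaces were found by minimization by Meeks \& Yau \cite{MY}, and by degree theory by Tomi \& Tromba \cite{TT} and White \cite{W89}. When all normal directions are timelike, the area is maximized instead. This case was treated by Bartnik \& Simon \cite{BS} and Bartnik \cite{B88} for hypersurfaces, and by Li \cite{Li} and Labourie, Toulisse \& Wolf \cite{LTW} in space forms of higher index. Eichmair \cite{E} solved the Plateau problem for marginally outer trapped surfaces, where one component of $\vec H$ vanishes and the surface lies in a given slice.

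In \eqref{P} the normal bundle has signature $(1,1)$, which causes two difficulties. First, solutions are saddle points of the area with infinite index and coindex, so the direct method does not apply. Second, a limit of solutions may cease to be spacelike. Points where the induced metric degenerates already occur in the Weierstrass representation in Minkowski space, see Ma, Wang \& Wang \cite{MWW}.

The closest earlier work is the maximin construction of Wall \cite{Wall}, adapted to finite boundaries by Sanches \& Weinberg \cite{SW} and by Grado-White, Marolf \& Weinberg \cite{GMW}. One minimizes the area on each achronal slice and then maximizes over the slices. Under the null energy condition
\begin{equation}\label{NEC}\tag{NEC}
\Ric(L,L)\ge 0\qquad\text{for every null vector } L,
\end{equation}
Wall argued that the outcome is acausal and extremal. His argument treats the optimal surface as regular, whereas the optimal slice is a priori only Lipschitz and its induced metric may degenerate. We know of no existence theorem for smooth spacelike solutions of \eqref{P}, apart from cases that reduce to one of the problems above or to an ordinary differential equation, explicit examples, and perturbations of these.

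To state our result, let $M$ be globally hyperbolic and let $\Sigma\subseteq M$ be a smooth, compact, acausal spacelike hypersurface with boundary $Y$ and second fundamental form $\second$. Let $H$ be the mean curvature of $Y$ in $\Sigma$, with the sign that makes it positive for a Euclidean ball. The surface $Y$ is \emph{untrapped} if
\[
H>|\tr_Y\second|,
\]
that is, if the light rays leaving $Y$ orthogonally towards the inside converge initially, both to the future and to the past. We call $\Sigma$ an \emph{untrapped ball} if
\begin{itemize}
\item[-] it is diffeomorphic to the closed unit ball $\overline B\subseteq\R^3$;
\item[-] its boundary is untrapped;
\item[-] its Cauchy development $D(\Sigma)$ is precompact.
\end{itemize}
The last requirement keeps $\Sigma$ away from singularities, and is the one used for hypersurfaces in \cite{B88,MM}. Our main assumption says that $\Sigma$ can be shrunk to a point without meeting a horizon.

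\begin{hypU}
There is a smooth family of embeddings $\Phi_s:\overline B\to M$, $0<s\le1$, whose images $\Sigma_s$ are untrapped balls, such that $\Sigma_1=\Sigma$ and $\Phi_s(x)=\Phi(sx)$ for small $s$. Here $\Phi$ is a fixed spacelike embedding of a neighbourhood of $0\in\R^3$.
\end{hypU}

\begin{example}
Hypothesis (U) holds if $D(\Sigma)$ is precompact and some diffeomorphism $\overline B\to\Sigma$ sends every sphere centred at the origin to an untrapped surface. For a centred ball in a spherically symmetric spacetime, it is enough that the area radius have spacelike gradient along $\Sigma$. In general the balls $\Sigma_s$ need not be nested, nor lie in a common slice. This freedom is used in Appendix \ref{app}, where we treat anti-de Sitter space.
\end{example}

\begin{theorem}\label{main}
Let $(M,g)$ be a globally hyperbolic spacetime of dimension $3+1$ satisfying \eqref{NEC}, and let $\Sigma$ satisfy {\rm (U)}. Let $\Gamma\subseteq\partial\Sigma$ be any smooth Jordan curve. Denote by $\mathscr X(\Gamma)$ the set of smoothly embedded, spacelike, acausal closed discs $X\subseteq D(\Sigma)$ that solve \eqref{P}. Then:
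\begin{enumerate}[label=(\roman*)]
\item $\mathscr X(\Gamma)$ is not empty;
\item if $X\in\mathscr X(\Gamma)$, then $X\setminus\Gamma$ lies in the interior of $D(\Sigma)$;
\item $\mathscr X(\Gamma)$ is compact in the $C^\infty$ topology. In particular, it has an element of least area.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem_local}
The proof uses \eqref{NEC} only in a neighbourhood of the closure of $\bigcup_sD(\Sigma_s)$.
\end{remark}

The scheme of the proof comes from the work of Maniscalco \& Mari \cite{MM} on surfaces in $(2+1)$-dimensional spacetimes whose mean curvature is a measure; see \cite{DM,Ma} for later results in codimension one. There, too, no pointwise bound is available for the tilt function $w$, which measures how close the surface is to being null. They bound the integral of $w^2$ with respect to the induced area by testing the equation with an exponential of the time function. They then use the fact that the surface has dimension two to exclude light segments.

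We follow the same two steps, and Proposition \ref{energy} is the counterpart of their energy estimate. Their second step rests on the Jacobi equation and on the positivity of the squared norm of the second fundamental form, which fails in our signature. We use instead that, in dimension two, $\int w^2\,dA$ is comparable to the Dirichlet energy of a conformal parametrization. This yields a smooth limit map, whose induced metric could still vanish somewhere. Proposition \ref{nonull} shows that such a degeneration cannot occur in a limit of acausal surfaces.

Other ingredients have known sources. The degree argument follows \cite{TT,W89}. The deduction of an area bound from the absence of closed stationary varifolds, and the maximum principle for varifolds, are modelled on White \cite{W09,W10}; Lorentzian varifolds with null directions were studied in \cite{BNO}. The principle that, under \eqref{NEC}, light sheets are barriers for extremal surfaces and prevent them from becoming null separated is taken from \cite{Wall,SW}. The rescaling in Proposition \ref{nonull} is a version of Penrose's limit \cite{P}.

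Theorem \ref{main} does not prove the whole of Wall's proposal. We do not show that one of our discs realizes the maximin area, and we do not treat curves at conformal infinity. Moreover, (U) is used in an essential way to bound the area, which leaves the following

\begin{question}
Does Theorem \ref{main}(i) hold for every untrapped ball, without Hypothesis {\rm (U)}?
\end{question}

\section{Preliminaries}

Our reference for causality theory is \cite{O}. We write $p\le q$ if $p=q$ or if a future directed causal curve joins $p$ to $q$.

\begin{notation}
We fix a smooth function $\tau$ on $M$ with timelike gradient. The symbols $\nabla$ and $\Box=\tr_g\nabla^2$ refer to $g$, while $|\cdot|$ is the norm of an auxiliary Riemannian metric. The open unit disc $\DD\subseteq\C$ has coordinate $z=re^{i\theta}$ and flat Laplacian $\Delta$. An \emph{optical function} is a smooth function whose gradient is null and nowhere zero. If $u$ is optical, then $\nabla^2u(\nabla u,\cdot)=0$, and $\Box u$ is the null expansion of its level sets in the direction $\nabla u$.
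\end{notation}

\subsection*{Cauchy developments}
Let $\Sigma$ be a compact acausal spacelike hypersurface with boundary $Y$, and put $\mathring\Sigma=\Sigma\setminus Y$. By \cite[Theorem 1.1]{BeS}, $\Sigma$ is contained in a smooth spacelike Cauchy hypersurface $S$. Let $T$ be the future unit normal of $S$. Let $\delta$ be the signed distance from $Y$ in $S$, positive in $\mathring\Sigma$, and let $\nu$ be its gradient in $S$.

The \emph{shadow} $\mathcal S(p)$ of $p\in M$ is the set of $y\in S$ with $y\le p$ or $p\le y$. By global hyperbolicity, it consists of the points where the causal geodesics through $p$ cross $S$. We set
\[
D=D(\Sigma)=\{p:\mathcal S(p)\subseteq\Sigma\},\qquad
W=W(\Sigma)=\{p:\mathcal S(p)\subseteq\mathring\Sigma\}.
\]

\begin{lemma}\label{dev}
Suppose that $\Sigma$ is connected.
\begin{enumerate}[label=(\roman*)]
\item $D$ is closed and connected, $W$ is open, and both are causally convex. No point of $D$ is timelike related to a point of $S\setminus\mathring\Sigma$.
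\item Near $Y$ there are optical functions $u^\pm$ with $u^\pm=\delta$ and $\nabla u^\pm=\nu\pm T$ on $S$. Near $Y$,
\[
D=\{u^+\ge0,\ u^-\ge0\},\qquad W=\{u^+>0,\ u^->0\}.
\]
The surface $Y$ is untrapped if and only if $\Box u^\pm<0$ on $Y$.
\item Let $\Sigma_a$ depend smoothly on a parameter $a$. Then the set of $(a,p)$ with $p\in D(\Sigma_a)$ is closed, and the set of $(a,p)$ with $p\in W(\Sigma_a)$ is open. If $D(\Sigma_{a_0})$ is compact, each of its neighbourhoods contains $D(\Sigma_a)$ for $a$ near $a_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The crossing point with $S$ depends continuously on the causal geodesic, and the causal directions at a point form a compact set. Moreover, $\mathcal S(p)$ shrinks when $p$ moves towards $S$ along a causal curve, and a point of $S$ timelike related to $p$ is interior to $\mathcal S(p)$. This gives (i).

The functions $u^\pm$ are given by the method of characteristics, and $\Box u^\pm=-H\pm\tr_Y\second$ on $Y$. Along future directed causal curves $u^+$ does not increase and $u^-$ does not decrease, and each is constant along its own gradient lines. Hence $\min\{u^+(p),u^-(p)\}=\min_{\mathcal S(p)}\delta$ for $p$ near $Y$, which gives (ii).

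For (iii), note that $p\in D$ (respectively, $p\in W$) if and only if every causal geodesic through $p$ meets $\Sigma$ (respectively, $\mathring\Sigma$). The second condition is open by transversality. The first is closed, because causal geodesic segments with endpoints in a compact set form a compact family. Finally, let $U$ be a precompact open neighbourhood of $D(\Sigma_{a_0})$. For $a$ near $a_0$ the connected set $D(\Sigma_a)$ meets $U$ and misses $\partial U$, so it lies in $U$.
\end{proof}

\subsection*{Conformal pairs and the tilt function}
A pair $e=(e_1,e_2)$ of vectors at a point of $M$ is \emph{conformal} if $g(e_i,e_j)=\mu\,\delta_{ij}$ for some number $\mu$. Two orthogonal vectors cannot both be timelike, so $\mu\ge0$. If $\mu=0$, then $e_1$ and $e_2$ are multiples of a single null vector. For a function $f$ and a vector field $V$ we write
\begin{gather*}
|e|^2=\sum_i|e_i|^2,\qquad |df(e)|^2=\sum_i df(e_i)^2,\\
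\Delta_ef=\sum_i\nabla^2f(e_i,e_i),\qquad \diver_eV=\sum_ig(\nabla_{e_i}V,e_i).
\end{gather*}
Over a compact set, $g+C\,d\tau^2$ is Riemannian for large $C$, so
\begin{equation}\label{norm}
C^{-1}|e|^2\le\mu+|d\tau(e)|^2\le C|e|^2 .
\end{equation}

A smooth map $F$ from a planar domain to $M$ is \emph{conformal} if $e=(\partial_1F,\partial_2F)$ is a conformal pair at each point. We allow the conformal factor $\mu$ to vanish. If $F$ is also harmonic, then
\begin{equation}\label{harm}
\Delta(f\circ F)=\Delta_ef,\qquad \sum_i\partial_i\big(g(V\circ F,\partial_iF)\big)=\diver_eV .
\end{equation}
Where $\mu>0$, a conformal map is a spacelike immersion, and it is harmonic if and only if it is extremal. Its \emph{tilt function} $w\ge1$ is the Lorentzian length of the normal part of the unit vector along $\nabla\tau$, that is,
\[
w^2=1+\frac{|d\tau(e)|^2}{-g(\nabla\tau,\nabla\tau)\,\mu}.
\]
By \eqref{norm}, $w^2\,dA$ is comparable to the energy density $|dF|^2\,dx$.

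\begin{lemma}\label{optical}
Let $u$ be an optical function. For conformal pairs over a compact set,
\[
|\Delta_eu-\mu\,\Box u|\le C\,|e|\,|du(e)| .
\]
\end{lemma}

\begin{proof}
Complete $L=\nabla u$ locally to a frame $L,\underline L,E_1,E_2$, with $\underline L$ null, $g(L,\underline L)=1$, and $E_1,E_2$ orthonormal and orthogonal to both. Write $e_i=a_iL+b_i\underline L+\xi_i$, so that $b_i=du(e_i)$. Let $\Xi$ be the $2\times2$ matrix with columns $\xi_1,\xi_2$ in the basis $E_1,E_2$. Conformality gives $\Xi^t\Xi=\mu I+O(|e||b|)$. The symmetric matrix $\Xi\,\Xi^t$ has the same eigenvalues, so $\Xi\,\Xi^t=\mu I+O(|e||b|)$ as well. Since $\nabla^2u(L,\cdot)=0$,
\[
\Delta_eu=\sum_{k,l}\nabla^2u(E_k,E_l)\,(\Xi\,\Xi^t)_{kl}+O(|e||b|)=\mu\,\Box u+O(|e||b|).\qedhere
\]
\end{proof}

\subsection*{Two classical results}

\begin{theorem}[Hartman \& Wintner \cite{HW}]\label{HW}
Let $y$ be a smooth $\R^n$-valued map near $0\in\C$ with $y(0)=0$ and $|\Delta y|\le C(|y|+|dy|)$. Then either $y$ vanishes near $0$, or its Taylor expansion has the form
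\[
y=\re(Az^k)+O(|z|^{k+1}),\qquad k\ge1,\quad A\in\C^n\setminus\{0\}.
\]
\end{theorem}

\begin{theorem}[Galloway {\cite[Theorem II.1]{G}}]\label{Gal}
Let $\mathcal N_1,\mathcal N_2$ be smooth null hypersurfaces through a point $q$, with $\mathcal N_1$ on the future side of $\mathcal N_2$ near $q$. If their future null expansions satisfy $\theta_1\le0\le\theta_2$, then they coincide near $q$.
\end{theorem}

\section{Barriers, and consequences of Hypothesis (U)}

\subsection{Barriers}
In this subsection $\Sigma$ is any untrapped ball, and \eqref{NEC} holds on $D$. The boundary of $D$ is in general not smooth, so we support it by smooth null hypersurfaces.

\begin{lemma}\label{barrier}
Each $q\in D\setminus W$ lies on a compact null geodesic segment $\eta\subseteq D\setminus W$ with the following property. On a neighbourhood $U$ of $\eta$ there is an optical function $u$ such that
\[
\Box u<0,\qquad u\ge0\ \text{ on }U\cap D,\qquad \{u=0\}\cap D=\eta .
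\]
\end{lemma}

\begin{proof}
There is $y\in Y\cap\mathcal S(q)$, and up to reversing time $y\le q$. By Lemma \ref{dev}(i), $q$ lies on the null geodesic $\eta$ with $\eta(0)=y$ and $\eta'(0)=\nu+T$. Since $D$ is compact and causally convex, and $u^-<0$ on $\eta$ just before $y$, the part of this geodesic in $D$ is a segment $\eta([0,b])$. It misses $W$, because $y$ is in the shadow of each of its points. There is no focal point of $Y$ on $\eta([0,b))$, for otherwise $\eta(b)$ would be timelike related to $Y$ \cite[Proposition 10.48]{O}.

Near $y$ in $S$ put $\tilde\delta=\delta+\kappa\operatorname{dist}_S(\cdot,y)^2$, with $\kappa>0$ small. At $y$, the null second fundamental form of $\tilde Y=\{\tilde\delta=0\}$ in the direction $\nu+T$ exceeds that of $Y$ by $2\kappa$ times the metric. Its trace is therefore still negative, and by strict comparison $\tilde Y$ has no focal point on the closed segment $\eta([0,b])$.

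Let $\tilde\nu$ be the gradient of $\tilde\delta$ in $S$. The null geodesics issuing from the points of $S$ near $y$ with velocity $\tilde\nu+g(\tilde\nu,\tilde\nu)^{1/2}\,T$ then foliate a neighbourhood $U$ of $\eta([0,b])$. Extending $\tilde\delta$ constantly along them gives an optical function $u$. By the Raychaudhuri equation and \eqref{NEC}, $\Box u<0$ on the segment, hence on $U$ after shrinking it. If $p\in U\cap D$, the geodesic through $p$ starts from a point of $\Sigma$. On $\Sigma$ we have $\tilde\delta\ge0$, with equality only at $y$. The remaining claims follow.
\end{proof}

\begin{lemma}\label{confine}
Let $F:\cD\to D$ be smooth, conformal and harmonic. Suppose that $F(\partial\DD)\subseteq Y$ and that $F$ is not constant on $\partial\DD$. Then
\begin{equation}\label{strict}
F(\DD)\subseteq W,\qquad \partial_r(u^\pm\circ F)<0\ \text{ on }\partial\DD .
\end{equation}
Moreover, $\mu>0$ on $\partial\DD$.
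\end{lemma}

\begin{proof}
If $u$ is optical and $\Box u\le0$, then \eqref{harm} and Lemma \ref{optical} give
\begin{equation}\label{super}
\Delta(u\circ F)\le C\,|d(u\circ F)|
\end{equation}
locally, so the strong maximum principle and Hopf's lemma apply to $u\circ F$.

Suppose that $z\in\DD$ and $F(z)\notin W$, and take $\eta,u$ from Lemma \ref{barrier}. Then $u\circ F$ has the local minimum $0$ at $z$, so it vanishes near $z$. Thus $F$ maps a neighbourhood of $z$ into $\eta$, and $\mu=0$ there. It follows that $\DD\setminus F^{-1}(W)$ is open and closed in $\DD$. If it were all of $\DD$, then $\mu\equiv0$ and $F$ would be constant on $\partial\DD$, because $Y$ is spacelike. Hence $F(\DD)\subseteq W$.

Hopf's lemma for $u^\pm\circ F$ gives the second part of \eqref{strict}. On $\partial\DD$ write $\partial_rF=a\nu+bT+\xi$ with $\xi$ tangent to $Y$. Then $a\mp b<0$, so $\mu\ge a^2-b^2>0$.
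\end{proof}

\subsection{Reduction to a family of metrics}
We now assume (U), and transfer all the balls $\Sigma_s$ to a fixed domain. Extend $\Phi_s$, smoothly in $s$, to a slightly larger open ball $B'$, keeping it spacelike and acausal, and equal to $\Phi(s\,\cdot)$ for small $s$. Let $\mathrm{Fl}_t$ be the flow of a complete future directed timelike vector field on $M$. For $s>0$ the map
\[\Xi_s:\Omega=\R\times B'\to M,\qquad \Xi_s(t,x)=\mathrm{Fl}_{st}(\Phi_s(x)),
\]
is an embedding whose image contains $D(\Sigma_s)$. Put $g_s=s^{-2}\,\Xi_s^*g$. For small $s$ the coefficients of $g_s$ at $p$ are those of a fixed metric at $sp$. So the family extends smoothly to $s=0$, and $g_0$ has constant coefficients. For every $s$ the vector $\partial_t$ is timelike and $\{t=0\}$ is spacelike.

For $s>0$ we view $(\Omega,g_s)$ as an open subset of $(M,s^{-2}g)$, and for $s=0$ as an open subset of Minkowski space $(\R^4,g_0)$. Causal notions refer to these ambient spacetimes, and $\le_s$ is the causal relation. From now on $|\cdot|$ is the Euclidean norm of $\R^4$.

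Choose a smooth isotopy $\gamma_s:\partial\DD\to\{0\}\times\partial B$, $s\in[0,1]$, from the equator $\{x^3=0\}$ to $\Xi_1^{-1}(\Gamma)$, and let $\Gamma_s$ be the image of $\gamma_s$. Choose functions $\phi_s$ on $\partial B$, smooth in $s$, with $\Gamma_s$ as a regular zero set, and define
\[
\Sigma^{s,\eps}=\{0\}\times\{\varrho x: x\in\partial B,\ 0\le\varrho\le1+\eps\phi_s(x)\}.
\]
The boundary of $\Sigma^{s,\eps}$ contains $\Gamma_s$ for every $\eps$. Let $D^{s,\eps},W^{s,\eps}$ be the corresponding sets for $g_s$, and put $D^s=D^{s,0}$, $W^s=W^{s,0}$.

\begin{lemma}\label{family}
There is $\eps_0>0$ such that the following hold for $s\in[0,1]$ and $|\eps|\le\eps_0$.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} $\Sigma^{s,\eps}$ is an untrapped ball for $g_s$.
\item\label{P2} In $[0,1]\times[-\eps_0,\eps_0]\times\Omega$, the set $\{p\in D^{s,\eps}\}$ is compact and the set $\{p\in W^{s,\eps}\}$ is open.
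\item\label{P3} If $(s_j,p_j,q_j)\to(s,p,q)$ in $[0,1]\times\Omega\times\Omega$ and $p_j\le_{s_j}q_j$, then $p\le_sq$. If moreover $p=q$ and $p_j\ne q_j$, every limit point of $(q_j-p_j)/|q_j-p_j|$ is causal for $g_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $s$ bounded away from $0$, \ref{P1} and \ref{P2} follow from Lemma \ref{dev}, since being untrapped is an open condition. Property \ref{P3} follows from the closedness of $\le$ and strong causality.

At $s=0$, the set $\Sigma^{0,0}$ is a solid ellipsoid in a spacelike hyperplane, hence an untrapped ball. As $s\to0$, $g_s\to g_0$ smoothly on compact sets. By strong causality at $\Phi(0)$, causal curves of $M$ joining points close to $\Phi(0)$ stay close to it. So, for small $s$, those joining points of a given compact subset of $\Omega$ stay in a fixed compact subset of $\R^4$, on which $g_s$ is defined and converges to $g_0$. The same arguments then apply at $s=0$.
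\end{proof}

\section{Outline of the proof of Theorem \ref{main}}

\begin{definition}\label{adm}
A pair $(s,F)$ is \emph{admissible} if $F:\cD\to\Omega$ is smooth, conformal and harmonic for $g_s$, and
\begin{enumerate}[label=(\alph*)]
\item $F=\gamma_s\circ\varphi$ on $\partial\DD$, where $\varphi$ is a diffeomorphism of $\partial\DD$ that fixes $1,i,-1$;
\item $F(\cD)\subseteq D^s$;
\item $\mu>0$ on $\cD$, and $F(z)\le_sF(z')$ only if $z=z'$.
\end{enumerate}
We denote by $\mathscr M$ the set of admissible pairs.
\end{definition}

By uniformization, the discs in $\mathscr X(\Gamma)$ correspond to the admissible pairs with $s=1$. We shall prove that $\mathscr M$ connects $s=0$ to $s=1$.

\smallskip
\noindent\textbf{Step 1.} \emph{Existence of a limit.} A sequence in $\mathscr M$ subconverges smoothly to a conformal harmonic map. This relies on a tilt bound at the boundary (Proposition \ref{bdry}) and on the energy estimate (Proposition \ref{energy}), which together give a gradient bound (Proposition \ref{gradient}).

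\smallskip
\noindent\textbf{Step 2.} \emph{The limit is spacelike.} This follows from Lemma \ref{confine} at the boundary and from Proposition \ref{nonull} in the interior.

\smallskip
\noindent\textbf{Step 3.} \emph{The limit is embedded and acausal.} In particular, no light segment joins two of its points. Hence $\mathscr M$ is compact.

\smallskip
\noindent\textbf{Step 4.} \emph{The Fredholm problem.} $\mathscr M$ is an open subset of the zero set of a Fredholm map of index one, and over $s=0$ it consists of one nondegenerate point.

\smallskip
\noindent\textbf{Step 5.} \emph{Conclusion.} A degree argument modulo $2$ gives a point of $\mathscr M$ over $s=1$.

\section{Main estimates}

Constants denoted by $C$ or $c$ may depend on the data fixed above, but not on the admissible pair.

\subsection{Tilt estimate at the boundary}

\begin{prop}\label{bdry}
If $(s,F)\in\mathscr M$, then $|\partial_rF|\le C\,|\partial_\theta F|$ on $\partial\DD$.
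\end{prop}

\begin{proof}
Let $I$ be the set of $\eps\in[-\eps_0,\eps_0]$ for which $F(\cD)\subseteq D^{s,\eps}$. It contains $0$, and it is closed by \ref{P2}. If $\eps\in I$, then \eqref{strict} holds for $\Sigma^{s,\eps}$ by Lemma \ref{confine}. The functions $u^\pm$ of the nearby balls depend smoothly on $\eps$, and their compositions with $F$ vanish on $\partial\DD$. So they are positive in a fixed collar of $\partial\DD$ in $\DD$. Outside the collar, the image of $F$ is a compact subset of $W^{s,\eps}$, and we use \ref{P2}. Thus $I$ is open, and $I=[-\eps_0,\eps_0]$.

At a point of $\partial\DD$ write $-\partial_rF=bT+\xi$, with $\xi$ tangent to $\{t=0\}$. Let $\nu_\pm$ be the inward unit normals of $\partial\Sigma^{s,\pm\eps_0}$ in $\{t=0\}$. By \eqref{strict}, $|b|<g_s(\xi,\nu_\pm)$. Since $d\phi_s\ne0$ along $\Gamma_s$, the angle between $\nu_+$ and $\nu_-$ is bounded below. Averaging the two inequalities gives $b^2\le(1-c)\,g_s(\xi,\xi)$. Therefore
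\[
|\partial_rF|^2\le C\,g_s(\partial_rF,\partial_rF)=C\,g_s(\partial_\theta F,\partial_\theta F)\le C\,|\partial_\theta F|^2 .\qedhere
\]
\end{proof}

\subsection{Energy bound (integral tilt estimate)}
We test the equation with a suitable vector field. It is found by duality, and an exponential of the time function takes care of the null directions.

\begin{lemma}\label{field}
For each $s\in[0,1]$ there is a smooth vector field $V$ such that $\diver_eV>0$ for every nonzero $g_s$-conformal pair $e$ over $D^s$.
\end{lemma}

\begin{proof}
At a given point we can prescribe $\nabla V=\mathrm{Id}+d\tau\otimes\nabla\tau$, and then by \eqref{norm}
\begin{equation}\label{point}
\diver_eV=2\mu+|d\tau(e)|^2>0
\end{equation}
there. In Minkowski space, with $\tau$ linear, this can be done at all points at once. So let $s>0$. We work in $(M,g)$.

Let $\mathcal C$ be the compact set of conformal pairs over $D(\Sigma_s)$ with $|e|=1$. If the claim fails, the linear space of functions $e\mapsto\diver_eV$ misses the open cone of positive functions in $C(\mathcal C)$. By the Hahn--Banach theorem there is a probability measure $m$ on $\mathcal C$ with
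\begin{equation}\label{stat}
\int_{\mathcal C}\diver_eV\,dm(e)=0\qquad\text{for every } V .
\end{equation}
Let $Z\subseteq D(\Sigma_s)$ be the support of the projection of $m$ to $M$. We claim that, for each $\sigma\in(0,1]$,
\begin{equation}\label{claim}
Z\subseteq D(\Sigma_\sigma)\quad\Longrightarrow\quad Z\subseteq W(\Sigma_\sigma).
\end{equation}
Given this, the set of $\sigma$ with $Z\subseteq D(\Sigma_\sigma)$ is nonempty, open and closed, by Lemma \ref{dev}(iii). Letting $\sigma\to0$ we find $Z=\{\Phi(0)\}$, and then \eqref{point} contradicts \eqref{stat}.

Suppose that \eqref{claim} fails, and apply Lemma \ref{barrier} at a point of $Z\setminus W(\Sigma_\sigma)$. After shrinking $U$ around $\eta$, we may assume that $\overline U$ is compact, that $\Box u\le-c$ on $\overline U$, and that $u\ge c$ on $Z\cap\partial U$. Consider
\[
\rho=\eps e^{\lambda\tau}-u .
\]
If a conformal pair over $\overline U$ satisfies $d\rho(e)=0$, then $|du(e)|=\eps\lambda e^{\lambda\tau}|d\tau(e)|$. For such a pair, Lemma \ref{optical} and \eqref{norm} give
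\begin{align*}
\Delta_e\rho&\ge c\mu+\eps\lambda e^{\lambda\tau}\big(\lambda|d\tau(e)|^2-C|e|^2\big)\\
&\ge\big(c-C\eps\lambda e^{\lambda\tau}\big)\mu+\eps\lambda e^{\lambda\tau}(\lambda-C)\,|d\tau(e)|^2,
\end{align*}
with $C$ independent of $\lambda$ and $\eps$. We first fix $\lambda>C$ and then take $\eps>0$ small. Then $\Delta_e\rho>0$ whenever $e\ne0$ and $d\rho(e)=0$.

Since $u$ vanishes somewhere on $Z\cap U$, for small $\eps$ the maximum of $\rho$ on $Z\cap\overline U$ is attained at some $p\in U$. We subtract from $\rho$ the fourth power of a coordinate distance from $p$, so that the maximum is strict. Put $f=e^{\Lambda\rho}$. By compactness, for large $\Lambda$ the quantity
\[
\Delta_ef=\Lambda f\,\big(\Delta_e\rho+\Lambda|d\rho(e)|^2\big)
\]
is positive for all unit conformal pairs at $p$, and hence over a neighbourhood $U'$ of $p$.

Let $\chi\in C_c^\infty(U')$ be nonnegative and equal to $1$ near $p$. Let $\psi$ be smooth and nondecreasing, with $\psi(f(p))>0$ and $\psi=0$ on $(-\infty,f(p)-\beta]$. For small $\beta>0$, the function $\psi(f)$ vanishes on $Z\cap\operatorname{spt}d\chi$. Over $Z$, the field $V=\chi\,\psi(f)\nabla f$ then satisfies
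\[
\diver_eV=\chi\,\big(\psi(f)\,\Delta_ef+\psi'(f)\,|df(e)|^2\big)\ge0,
\]
with strict inequality near $p$. This contradicts \eqref{stat}.
\end{proof}

By \ref{P2}, a field that works for $s$ also works for nearby values of $s$. Covering $[0,1]$ by finitely many intervals and multiplying by constants, we obtain for each $s$ a field $V_s$ such that, over $D^s$,
\begin{equation}\label{Vs}
|V_s|\le C,\qquad \diver_eV_s\ge|e|^2\quad\text{for all $g_s$-conformal pairs $e$.}
\end{equation}

\begin{prop}\label{energy}
If $(s,F)\in\mathscr M$, then $\int_\DD|dF|^2\,dx\le C$. Equivalently, the area of $F$ and the integral of the square of its tilt function are uniformly bounded.
\end{prop}

\begin{proof}
By \eqref{Vs}, \eqref{harm} and Proposition \ref{bdry},
\[
\int_\DD|dF|^2\,dx\le\int_{\partial\DD}g_s(V_s,\partial_rF)\,d\theta\le C\int_{\partial\DD}|\partial_\theta F|\,d\theta .
\]
The last integral is the Euclidean length of $\Gamma_s$.
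\end{proof}

\subsection{Gradient bound}
We first record the boundary regularity that we need. Near a point of $\Gamma_s$ choose coordinates $y^0,\dots,y^3$ in which $\Gamma_s$ is the $y^1$-axis and $\partial_1$ is orthogonal to the other coordinate vectors along it. A conformal harmonic map with boundary on $\Gamma_s$ satisfies
\begin{equation}\label{system}
\Delta y^\alpha=Q^\alpha(y)(dy,dy),\qquad y^0=y^2=y^3=\partial_ry^1=0\ \text{ on }\partial\DD,
\end{equation}
with $Q^\alpha$ quadratic in $dy$. Each component solves a Dirichlet or a Neumann problem. So a local bound for $|dF|$ gives local bounds for all derivatives up to the boundary, by $L^p$ and Schauder estimates.

\begin{prop}\label{gradient}
If $(s,F)\in\mathscr M$, then $|dF|\le C$ on $\cD$.
\end{prop}

\begin{proof}
By Proposition \ref{energy}, the three point condition and the Courant--Lebesgue lemma \cite{DHS}, the boundary values of admissible maps are equicontinuous.

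Suppose that $(s_j,F_j)\in\mathscr M$, $s_j\to s$, and $R_j=\max|dF_j|=|dF_j(z_j)|\to\infty$. A subsequence of $F_j(z_j+z/R_j)$ converges smoothly on compact sets to a map $G$, defined on the plane or on a closed half-plane. This map is conformal and harmonic for $g_s$, takes values in $D^s$, has finite energy, and satisfies $|dG(0)|=1$. In the case of a half-plane, $G$ is constant on the boundary line by equicontinuity, so $dG=0$ there by Proposition \ref{bdry}.

In both cases we can integrate \eqref{harm} by parts without boundary terms. For $0\le\chi\in C_c^\infty(\C)$, \eqref{Vs} gives
\[
\int\chi\,|dG|^2\le C\int|d\chi|\,|dG|\le C\,\|d\chi\|_{L^2}\|dG\|_{L^2}.
\]
In the plane there are cutoffs that tend to $1$ locally with $\|d\chi\|_{L^2}\to0$. Hence $G$ is constant, a contradiction.
\end{proof}

\subsection{Absence of null points}
The next result is local and needs no curvature assumption.

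\begin{prop}\label{nonull}
Let $(s_j,F_j)\in\mathscr M$, and suppose that $s_j\to s$ and $F_j\to F$ smoothly. Then the conformal factor $\mu$ of $F$ is either positive on $\DD$ or identically zero.
\end{prop}

\begin{proof}
Otherwise there is a point of $\DD$, which we take as the origin, where $\mu=0$ but near which $\mu$ does not vanish identically. We show that, after rescaling, $F$ converges to a polynomial map that cannot be approximated by acausal embeddings. We denote points of Minkowski space by $(u,v,\zeta)\in\R\times\R\times\R^2$, with metric $g_{\mathbb L}=-2\,du\,dv+d\zeta\cdot d\zeta$. The dot product is extended bilinearly to $\C^2$.

\smallskip
\emph{Expansion.} By Theorem \ref{HW}, $F-F(0)=\re(Az^l)+O(|z|^{l+1})$ with $A\ne0$. Conformality gives $g_s(A,A)=0$ at $F(0)$, that is, $(\re A,\im A)$ is a conformal pair. There are two cases.

Suppose first that this pair spans a spacelike plane. Then $l\ge2$, because $\mu(0)=0$. Put $k=l$. In suitable affine coordinates centred at $F(0)$, in which $g_s=g_{\mathbb L}$ at the origin,
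\begin{equation}\label{expansion}
\begin{gathered}
u=\re(az^l)+O(|z|^{l+1}),\qquad v=\re(bz^{2k-l})+O(|z|^{2k-l+1}),\\
\zeta=\re(Kz^k)+O(|z|^{k+1}),
\end{gathered}
\end{equation}
with $a=b=0$, $K\in\C^2\setminus\{0\}$ and $K\cdot K=0$.

Suppose instead that $A=aL$, with $a\in\C\setminus\{0\}$ and $L$ a real null vector. Take Fermi coordinates $(u,v,\zeta)$ along the null geodesic tangent to $L$, built from a parallel null frame. The geodesic is the $u$-axis, and the Christoffel symbols vanish on it. With $y=(v,\zeta)$ we thus have
\begin{equation}\label{fermi}
g_s=g_{\mathbb L}+O(|y|^2),
\end{equation}
and the harmonic map equation gives $|\Delta y|\le C|y|$ along $F$. The map $y$ does not vanish near $0$, since $\mu$ does not. By Theorem \ref{HW},
\[
(v,\zeta)=\re\big((b',K)z^k\big)+O(|z|^{k+1}),\qquad (b',K)\ne0,\quad k>l .
\]
Conformality and \eqref{fermi} yield $2u_zv_z=\zeta_z\cdot\zeta_z+O(|z|^{2k})$. Dividing by $u_z$,
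\[
v_z=\frac{k^2\,K\cdot K}{4la}\,z^{2k-l-1}+O(|z|^{2k-l}).
\]
Since $2k-l>k$, we conclude that $b'=0$ and $K\ne0$. Moreover \eqref{expansion} holds again, and $b=0$ if and only if $K\cdot K=0$.

\smallskip
\emph{Rescaling.} For $\lambda>0$ use the variable $z/\lambda$ in the domain, use the coordinates $(\lambda^{-l}u,\lambda^{l-2k}v,\lambda^{-k}\zeta)$ in the target, and multiply the metric by $\lambda^{-2k}$. This leaves $g_{\mathbb L}$ unchanged. In the second case the error in \eqref{fermi} becomes $O(\lambda^{2l})$. So in both cases, as $\lambda\to0$, the metric converges locally uniformly to $g_{\mathbb L}$, and $F$ converges locally in $C^1$ to
\[
P(z)=\big(\re(az^l),\ \re(bz^{2k-l}),\ \re(Kz^k)\big).
\]
The same is true for $g_{s_j}$ and $F_j$, provided $j=j(\lambda)$ tends to infinity fast enough. We obtain maps $P_n\to P$ in $C^1(\{|z|\le2\})$. By Definition \ref{adm}(c), they have the following property.
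\begin{itemize}
\item[$(*)$] Let $\mathcal K$ be a closed cone whose nonzero elements are $g_{\mathbb L}$-timelike. Then, for large $n$, we have $P_n(z)-P_n(z')\notin\mathcal K$ whenever $z\ne z'$.
\end{itemize}

\emph{The case $b\ne0$.} Here $a\ne0$ and $k>l$. Put $\omega=e^{2\pi i/k}$, so that $\omega^l\ne1$. The vector $P(\omega z)-P(z)$ has no $\zeta$-component, and its squared Lorentzian length is
\[
-2\,\re\big(a(\omega^l-1)z^l\big)\,\re\big(b(\omega^{-l}-1)z^{2k-l}\big).
\]
On the unit circle the two factors are nonzero and have different frequencies. Their product has mean zero and is not identically zero. So $P(\omega z)-P(z)$ is timelike for some $z$, which contradicts $(*)$.

\smallskip
\emph{The case $b=0$.} Here $K\cdot K=0$ and $k\ge2$, so the $\zeta$-component of $P$ is $z\mapsto z^k$ followed by a similarity. Hence, for large $n$, there is a closed curve $\ell$, close to the unit circle, which the $\zeta$-component of $P_n$ maps onto a round circle as a $k$-fold covering. Let $\iota:\ell\to\ell$ be a nontrivial deck transformation, and let $h=(u-v)\circ P_n$. The function $h\circ\iota-h$ is nonpositive where $h|_\ell$ is largest and nonnegative where it is smallest. So it vanishes at some $z\in\ell$. Then $\iota z\ne z$, and $P_n(\iota z)-P_n(z)$ is a real multiple of the timelike vector $\partial_u+\partial_v$. This again contradicts $(*)$.
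\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection*{Step 1: Existence of a limit}
\emph{Every sequence $(s_j,F_j)\in\mathscr M$ has a subsequence converging smoothly to a pair $(s,F)$, where $F:\cD\to D^s$ is conformal and harmonic for $g_s$ and $F(\partial\DD)=\Gamma_s$.}

\begin{proof}
This follows from Proposition \ref{gradient}, the estimates for \eqref{system}, and \ref{P2}.
\end{proof}

\subsection*{Step 2: The limit is spacelike}
\emph{We have $\mu>0$ on $\cD$ and $F(\DD)\subseteq W^s$, and $F$ satisfies Definition \ref{adm}(a).}

\begin{proof}
By Lemma \ref{confine}, $F(\DD)\subseteq W^s$ and $\mu>0$ on $\partial\DD$. Proposition \ref{nonull} then gives $\mu>0$ on $\DD$. The map $\gamma_s^{-1}\circ F|_{\partial\DD}$ is a local diffeomorphism of degree one that fixes $1,i,-1$, so (a) holds.
\end{proof}

\subsection*{Step 3: The limit is embedded and acausal}
\emph{The pair $(s,F)$ is admissible. Hence $\mathscr M$ is compact in $[0,1]\times C^\infty(\cD,\Omega)$.}

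\begin{proof}
A timelike curve between points of $D^s$ lies in $D^s\subseteq\Omega$, and timelike relations persist under perturbation. So $F(\cD)$ is achronal. Consider
\[
\mathcal R=\{(z,z')\in\cD\times\cD:\ z\ne z',\ F(z)\le_sF(z')\}.
\]
Since $F$ is a spacelike immersion, \ref{P3} shows that $\mathcal R$ stays away from the diagonal and is compact. The curve $\Gamma_s$ is acausal, and none of its points is causally related to a point of $W^s$. So $\mathcal R\subseteq\DD\times\DD$. We shall prove that the projection $\mathcal R_1$ of $\mathcal R$ to the first factor is open. Being also a compact subset of $\DD$, it must then be empty.

Let $(z,z')\in\mathcal R$, and let $X_1,X_2$ be the images of small disjoint discs around $z$ and $z'$.

\smallskip
\emph{Suppose that $F(z)\ne F(z')$.} By achronality, these points are joined by a null geodesic $\eta:[0,1]\to W^s$ normal to $X_1$ and $X_2$. By \cite[Proposition 10.48]{O}, neither surface has a focal point on $\eta((0,1))$. Near $\eta(1/2)$, the null geodesics close to $\eta$ and normal to $X_i$ therefore form a smooth null hypersurface $\mathcal N_i$. Its expansion $\theta_i$ starts from the value zero on $X_i$, because $X_i$ is extremal. The Raychaudhuri equation and \eqref{NEC} give $\theta_1\le0\le\theta_2$.

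No point of $\mathcal N_2$ is in the timelike future of a point of $\mathcal N_1$, as otherwise $X_2$ would meet the timelike future of $X_1$. So $\mathcal N_1$ is on the future side of $\mathcal N_2$, and by Theorem \ref{Gal} they coincide near $\eta(1/2)$. The generators issuing from the points of $X_1$ near $F(z)$ thus reach $X_2$, and $z$ is interior to $\mathcal R_1$.

\smallskip
\emph{Suppose that $F(z)=F(z')$.} Since $\partial_t$ is timelike, the projection $(t,x)\mapsto x$ immerses $X_1$ and $X_2$ into $B'$. The corresponding pieces of $F_j$ have disjoint projections, by Definition \ref{adm}(c). So the projections of $X_1$ and $X_2$ are tangent at their common point, and locally one lies on one side of the other.

After rotating the $x$-coordinates, both surfaces are graphs $(t,x^3)=f_i(x^1,x^2)$, and the difference $y=(y^0,y^3)=f_1-f_2$ satisfies $y^3\ge0$. Achronality and the fact that $\partial_t$ is timelike give $|y^0|\le Cy^3$. In nonparametric form, the equation $\vec H=0$ reads
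\[
h^{ab}(x,f,df)\,\partial^2_{ab}f=\mathcal B(x,f,df),
\]
where $h^{ab}$ is the inverse of the induced metric and $\mathcal B$ is smooth. Subtracting the two equations, we find $|\Delta y|\le C(|y|+|dy|)$ in isothermal coordinates for $X_1$ centred at the common point.

If $y$ did not vanish near that point, Theorem \ref{HW} would give it a nonzero leading term $\re(Az^k)$ with $k\ge1$. The $y^3$-component of this term is nonnegative, hence zero. The $y^0$-component is then zero too, because $|y^0|\le Cy^3$. This is a contradiction. So $X_1$ and $X_2$ coincide near $F(z)$, and again $z$ is interior to $\mathcal R_1$.
\end{proof}

\subsection*{Step 4: The Fredholm problem}
Let $\mathscr B$ be the set of triples $(s,F,a)\in[0,1]\times H^4(\DD,\Omega)\times\R^3$ such that $F$ satisfies Definition \ref{adm}(a) with $\varphi$ of class $H^{7/2}$. Fix a bounded linear extension operator $\mathcal E:H^{7/2}(\partial\DD)\to H^4(\DD)$, and write $F=F_0+\mathcal E(\gamma_s\circ\varphi)$ with $F_0=0$ on $\partial\DD$. This identifies $\mathscr B$ with an open subset of the product of $[0,1]$ and a separable affine Hilbert space.

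Let $\mathcal T_s(F)$ be the tension field of $F$ for $g_s$, whose vanishing means that $F$ is harmonic. Define the smooth map
\begin{gather*}
\Psi:\mathscr B\to H^2(\DD,\R^4)\times H^{5/2}(\partial\DD),\\
\Psi(s,F,a)=\big(\mathcal T_s(F),\ g_s(\partial_rF,\partial_\theta F)-a_0-a_1\cos\theta-a_2\sin\theta\big).
\end{gather*}
We identify $\mathscr M$ with $\mathscr M\times\{0\}\subseteq\mathscr B$.

\smallskip
\emph{The set $\mathscr M$ is open in $\Psi^{-1}(0)$, and along it $\Psi$ is Fredholm of index one. Over $s=0$ it consists of a single point, at which the differential of $\Psi|_{s=0}$ is invertible.}

\begin{proof}
If $\Psi(s,F,a)=0$, the Hopf differential $\mathcal H=g_s(F_z,F_z)$ is holomorphic, and on $\partial\DD$
\begin{equation}\label{hopf}
-2\im(z^2\mathcal H)=g_s(\partial_rF,\partial_\theta F)=a_0+a_1\cos\theta+a_2\sin\theta .
\end{equation}
The left-hand side has no Fourier modes of order $0$ or $\pm1$. Hence $a=0$ and $\mathcal H=0$. So $F$ is conformal and harmonic, and it is smooth by \eqref{system}.

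Let $(s_j,F_j,0)$ be zeros of $\Psi$ converging to an admissible pair. The convergence is in $C^2$. For large $j$, condition (b) of Definition \ref{adm} follows from \eqref{strict} and \ref{P2}, as in the proof of Proposition \ref{bdry}. Clearly $\mu_j>0$ for large $j$. If $F_j(z_j)\le_{s_j}F_j(z_j')$ with $z_j\ne z_j'$ along a subsequence, then by \ref{P3} both points tend to the same limit, and there $F$ maps a nonzero vector to a causal vector or to zero. This is impossible, so (c) holds. Thus $\mathscr M$ is open in $\Psi^{-1}(0)$.

Now fix $s$ and linearize at a point of $\mathscr M$, ignoring for the moment the three point condition and the variable $a$. A variation $\dot F$ is parallel to $\partial_\theta F$ on $\partial\DD$. Since $g_s(\partial_rF,\partial_\theta F)=0$, the principal part of the linearization is
\[
\dot F\mapsto\big(\Delta\dot F,\ g_s(\partial_r\dot F,\partial_\theta F)\big).
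\]
This boundary problem is elliptic, and it remains so when the covector $g_s(\cdot,\partial_\theta F)$ is replaced by any covector that is positive on $\partial_\theta F$. So we can deform $g_s$ linearly to the Euclidean metric in the boundary operator. The resulting problem is self-adjoint, hence the index is $0$. The three point condition lowers the index by three, the variable $a$ raises it by three, and $s$ raises it by one.

Finally let $s=0$. The components $t$ and $x^3$ of an admissible map are harmonic and vanish on $\partial\DD$, so they vanish. Hence $F$ is the normalized Riemann map onto the flat ellipse $\{t=x^3=0\}\cap\Sigma^{0,0}$, and this map is admissible.

Let $(\dot F,\dot a)$ be in the kernel of the linearization there. The components $t$ and $x^3$ of $\dot F$ vanish, so $\dot F=dF(\xi)$ for a vector field $\xi$ on $\cD$ tangent to the boundary. The linearization of \eqref{hopf} shows that $\dot a=0$ and $\dot{\mathcal H}=0$, so $\xi$ is conformal. It has three zeros on $\partial\DD$, hence $\xi=0$. Since the index is $0$, the differential is invertible.
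\end{proof}

\subsection*{Step 5: Conclusion}
Parts (ii) and (iii) of Theorem \ref{main} follow from Lemma \ref{confine} and Step 3. It remains to prove (i).

Fredholm maps are locally proper. By Steps 3 and 4, $\mathscr M$ therefore has a closed neighbourhood $\mathscr N\subseteq\mathscr B$ on which $\Psi$ is proper, is Fredholm of index one, and has no zeros outside $\mathscr M$. By the Sard--Smale theorem \cite{S}, there are values $y\to0$ that are regular for $\Psi|_{\mathscr N}$ and for its restrictions to $s=0$ and $s=1$.

For small such $y$, properness implies that $\Psi^{-1}(y)$ misses the topological boundary of $\mathscr N$. So $\Psi^{-1}(y)\cap\mathscr N$ is a compact one-dimensional manifold whose boundary lies in $\{s=0\}\cup\{s=1\}$. By properness and the inverse function theorem, exactly one boundary point lies in $\{s=0\}$. The number of boundary points is even, so at least one lies in $\{s=1\}$. Letting $y\to0$ and using properness once more, we find $(1,F)\in\mathscr M$. Then $\Xi_1(F(\cD))\in\mathscr X(\Gamma)$. \qed

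\appendix

\section{Application to anti-de Sitter space}\label{app}

Let $S^3_+=\{\chi<\pi/2\}$ be a hemisphere of the unit sphere, where $\chi$ is the distance from its pole. Anti-de Sitter space is $\R\times S^3_+$ with the metric
\[
g=\frac{-dt^2+g_{S^3}}{\cos^2\chi}.
\]
It is an Einstein manifold, so \eqref{NEC} holds. Every smooth spacelike section of its conformal boundary extends to a graph $\{t=h\}$, with $h$ smooth on the closed hemisphere and $|dh|<1$. In the holographic setting of \cite{HRT} one prescribes a curve on such a section and moves it to a large finite radius.

\begin{cor}
Let $h$ be as above. If $\chi_0<\pi/2$ is close enough to $\pi/2$, then every smooth Jordan curve on the sphere $\{t=h,\ \chi=\chi_0\}$ bounds a smooth, embedded, spacelike, acausal extremal disc.
\end{cor}

\begin{proof}
Extend the conformal factor from a slightly larger cap $\{\chi\le\chi_1\}$ to a smooth positive function on $S^3$. This gives a globally hyperbolic metric on $\R\times S^3$. Since the hemisphere is convex, the causal relation between its points is unchanged.

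For $\sigma\in[0,1]$ consider the ball $\{t=\sigma h,\ \chi\le\chi_0\}$. It is spacelike and acausal, and its Cauchy development is a compact subset of $\{\chi\le\chi_0\}$. Let $\vec H_0$ be the mean curvature vector of its boundary in the product metric, which is bounded uniformly in $\sigma$ and in $\chi_0$ near $\pi/2$. The vector $\partial_\chi$ is normal to this boundary, and in the metric $g$ the mean curvature vector is
\[
\cos^2\chi_0\,\big(\vec H_0-2\tan\chi_0\,\partial_\chi\big).
\]
For $\chi_0$ near $\pi/2$ it is spacelike and points inwards, so the boundary is untrapped for every $\sigma$.

At $\sigma=0$ we have a geodesic ball in a totally geodesic hyperbolic space, and it shrinks to its centre through concentric untrapped balls. Thus (U) holds, and the conclusion follows from Theorem \ref{main} and Remark \ref{rem_local}.
\end{proof}

\end{document}
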